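\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\vol}{vol}
\newcommand{\sig}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}

\title{On the F-signature and the boundedness of\\ strongly F-regular rings}
\author{Claude}
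\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}

Let $R$ be an F-finite local ring of prime characteristic $p$ and dimension $n$, and let $\sig(R)$ be its F-signature. Multiplication by the $p^e$-th root of an element is a linear map on $F_*^e(R)$, and we compare its determinant with the number of free summands of $F_*^e(R)$. This gives the inequality $\mult(R)\,\sig(R)^{n-1}\le n!$, in which the exponent is optimal. It also bounds the degrees of the generators of a graded ring. We deduce that the Fano varieties, and the polarized varieties, of given dimension and of F-signature at least $\eps>0$ form a bounded family, for all primes $p$ at once. These varieties lift to characteristic zero when $p$ is large, and the polarized ones satisfy an explicit very ampleness bound. Furthermore, we prove that the complete local rings over a finite field of given dimension and of F-signature at least $\eps$ form a compact space. Finally, we show that the F-signature controls symbolic powers, with a constant that is attained by the hypersurfaces $x^d+uv$.

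\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Introduction}

This chapter fixes the notation and describes the results, together with the work that precedes them. Terms not defined here are defined in Chapter \ref{ch:prelim}.

\section{Notation}

Rings are commutative and Noetherian. The letter $p$ is a prime number, $e$ is a positive integer and $q=p^e$. For a module $M$ over a ring $R$ of characteristic $p$, we write $F_*^e(M)$ for the group $M$ with the action $rF_*^e(m)=F_*^e(r^qm)$. The ring is F-finite if $F_*^1(R)$ is a finitely generated module. The ideal generated by the $q$-th powers of the elements of an ideal $J$ is $J^{[q]}$, and $P^{(m)}=P^mR_P\cap R$ is the $m$-th symbolic power of a prime ideal $P$.

If $(R,\m)$ is local, then $\mult(R)$ is its Hilbert--Samuel multiplicity and $\edim(R)$ is its embedding dimension. For a finitely generated $R$-module $M$, we denote by $\ell(M)$ its length, by $\mu(M)$ its minimal number of generators, and by $\sharp(M,R)$ the largest rank of a free direct summand. The F-signature of $R$ is $\sig(R)$. Throughout, $\eps$ is a positive real number.

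\section{Outline of the paper}

Chapter \ref{ch:prelim} contains the background in section \ref{sec:background} and five technical lemmas in section \ref{sec:lemmas}.

The F-signature measures the proportion of $F_*^e(R)$ that is free. It was defined by C.~Huneke and G.~Leuschke \cite{HL}, after work of K.~Smith and M.~Van den Bergh \cite{SV}, and K.~Tucker \cite{Tu} proved that it exists. By I.~Aberbach and G.~Leuschke \cite{AL}, it is positive exactly for strongly F-regular rings. K.~Alhazmy \cite[Section 6.1]{Al} computed it for the hypersurfaces $f+uv$ with $f$ a monomial. His formula shows that, in each dimension, only finitely many of these have F-signature at least $\eps$. This raises the question that we answer here: how large is the class of \emph{all} singularities of dimension $n$ with F-signature at least $\eps$?

It is known that $1/\sig(R)$ bounds the order of the local \'etale fundamental group (J.~Carvajal-Rojas, K.~Schwede and K.~Tucker \cite{CRST}) and the torsion of the class group (I.~Martin \cite{Ma}). Over $\mathbb C$ the role of the F-signature is played by C.~Li's normalized volume \cite{Li}, and there one has boundedness theorems. C.~Jiang \cite{Ji} proved that Fano varieties are bounded when their degrees and alpha invariants are bounded from below. C.~Xu and Z.~Zhuang \cite{XZ} proved that K-semistable Fano cone singularities are bounded when their volumes are bounded from below. These proofs rely on birational geometry in characteristic zero, notably on the work of C.~Birkar \cite{Bi}. We know of no earlier counterpart in characteristic $p$ in arbitrary dimension, nor of a bound for the multiplicity in terms of the dimension and the F-signature. The recent theorems of R.~Ajit and D.~Apsley \cite{AA} and of H.~Luo and T.~Polstra \cite{LuP} go in the opposite direction: they start from a fixed klt singularity and bound the F-signatures of its reductions from below.

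In Chapter \ref{ch:mult} we prove the estimate on which the paper rests (Theorem \ref{T:main}). If every $R$-linear map $F_*^e(R)\to R$ sends $F_*^e(g)$ into an ideal $J$, then
\[
 g\in\overline{J^{\,q\,\sig(R)}} .
\]
Containments of this kind, with a constant depending on the ring, are the usual way to show that the F-signature is positive \cite{AL,PT}. The new point is that the F-signature itself is an admissible constant. The proof takes the determinant of multiplication by $F_*^e(g)$, the map whose cokernel is studied in \cite{Al}. We deduce in section \ref{sec:mult} that
\[
 \mult(R)\le \frac{n!}{\sig(R)^{\,n-1}}
\]
for every strongly F-regular local ring of dimension $n$ (Theorem \ref{T:mult}). In section \ref{sec:symbolic} we deduce that $P^{(m)}\subseteq\overline{P^{\,m\sig(R)/h}}$ for every prime ideal $P$ of height $h$ (Theorem \ref{T:symbolic}). The existence of a uniform constant for symbolic powers in such rings is due to T.~Polstra \cite{Po}, and effective constants are studied in \cite{LuP}.

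Chapter \ref{ch:bounded} contains the boundedness theorems. We bound the degrees of the generators of a graded ring in section \ref{sec:generators} (Theorem \ref{T:gens}), and we prove a characteristic $p$ analogue of the theorem of Xu and Zhuang in section \ref{sec:graded} (Theorem \ref{T:graded}). Our main result is in section \ref{sec:varieties} (Theorem \ref{T:varieties}):
\begin{quote}
\emph{The Fano varieties and the polarized varieties of dimension $d$ and F-signature at least $\eps$, over all perfect fields of all positive characteristics, form a bounded family.}
\end{quote}
Consequently they lift to characteristic zero once $p$ exceeds a bound depending only on $d$ and $\eps$ (Corollary \ref{C:lift}). Section \ref{sec:ample} gives a very ampleness bound that is quadratic in $1/\eps$ (Theorem \ref{T:ample}). No resolution of singularities or minimal model program is used. A lower bound for the F-signature is a hypothesis throughout, and we do not decide whether smooth globally F-regular Fano varieties satisfy one automatically.

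Local rings with F-signature at least $\eps$ do not form a family of finite type. We prove in Chapter \ref{ch:compact} that over a finite field they form a compact space (Theorem \ref{T:compact}). In Chapter \ref{ch:examples} we use hypersurfaces $f+uv$ and Veronese rings to test the sharpness of the results.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Preliminaries}\label{ch:prelim}

The first section quotes the known results that we need. The second proves some lemmas that are used in the later chapters.

\section{General Background}\label{sec:background}

\subsection{Free summands and the F-signature}

\begin{notation}\label{N:local}
Let $(R,\m,K)$ be an F-finite local ring of characteristic $p$ and dimension $n\ge1$. We put
\[
 b=[K:K^p],\qquad r_e=b^eq^n,\qquad a_e(R)=\sharp(F_*^e(R),R).
\]
For an ideal $J$ we put
\[
 I_e(J)=\{g\in R \mid \phi(F_*^e(g))\in J \text{ for all } \phi\in\Hom_R(F_*^e(R),R)\}.
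\]
\end{notation}

The set $I_e(J)$ is an ideal, because $\phi$ may be composed with multiplication by any element of $F_*^e(R)$. The number $\sharp(M,R)$ is the largest $a$ for which $M$ maps onto $R^a$, and it is additive on direct sums.

\begin{definition}\cite{HL,Tu}
The F-signature of $R$ is $\sig(R)=\lim_{e\to\infty}a_e(R)/r_e$.
\end{definition}

\begin{proposition}\label{P:sig}
With Notation \ref{N:local}, the following hold.
\begin{enumerate}
\item[(a)] \cite{Tu} The limit $\sig(R)$ exists and lies in $[0,1]$. Moreover $\ell(R/I_e(\m))=a_e(R)/b^e$.
\item[(b)] \cite{AL,HH89} $\sig(R)>0$ if and only if $R$ is strongly F-regular. In this case $R$ is a normal Cohen--Macaulay domain.
\item[(c)] \cite{Ku} If $R$ is a domain, then $F_*^e(R)$ has rank $r_e$.
\end{enumerate}
\end{proposition}

\subsection{Integral closure and multiplicity}

By a \emph{valuation of} a domain $R$ we mean a discrete valuation $\nu$ of its fraction field, with value group $\mathbb Z$, that is nonnegative on $R$. We write $\nu(J)$ for the least value of $\nu$ on a nonzero ideal $J$.

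\begin{definition}
For a nonzero ideal $J$ of a domain $R$ and a real number $t\ge0$, let
\[
 \overline{J^t}=\{g\in R\mid \nu(g)\ge t\,\nu(J)\text{ for every valuation $\nu$ of $R$}\}.
\]
\end{definition}

When $t$ is an integer, this is the integral closure of $J^t$ \cite[Theorem 6.8.3]{HS}. The next statement is the Brian\c con--Skoda theorem. It follows from the cited result by passing to an infinite residue field and a minimal reduction of $J$.

\begin{proposition}\label{P:BS}\cite[Theorem 5.4]{HH90}
If $R$ is a strongly F-regular local ring of dimension $n\ge1$, then $\overline{J^{\,j+n-1}}\subseteq J^j$ for every nonzero ideal $J$ and every integer $j\ge1$.
\end{proposition}

\begin{proposition}\label{P:CM}
Let $(R,\m)$ be a Cohen--Macaulay local ring of dimension $n\ge1$.
\begin{enumerate}
\item[(a)] \cite{Ab} $\edim(R)\le\mult(R)+n-1$.
\item[(b)] $\binom{j+n-1}{n}\le\ell(R/\m^j)\le\mult(R)\binom{j+n-1}{n}$ for all $j\ge1$.
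\item[(c)] \cite{ST} Only finitely many Hilbert functions occur among the Cohen--Macaulay local rings of given dimension and multiplicity.
\end{enumerate}
\end{proposition}

Part (b) is the standard comparison of $\m$ with a minimal reduction.

\subsection{Graded rings and section rings}

\begin{notation}\label{N:graded}
A \emph{graded ring} is a finitely generated algebra $R=\bigoplus_{j\ge0}R_j$, of dimension $n\ge1$, over a perfect field $K=R_0$ of characteristic $p$. The generators need not have degree one. We write $\m=\bigoplus_{j>0}R_j$. The symbols $\sig(R)$, $\mult(R)$, $\edim(R)$ and $I_e(\m)$ refer to the local ring $R_\m$. We also put
\[
 a(R)=\max\{j\mid H^n_\m(R)_j\ne0\},\qquad
 \vol(R)=\lim_{m\to\infty}\frac{n!}{m^n}\sum_{j<m}\dim_KR_j .
\]
\end{notation}

If $\sig(R)>0$, then $R$ is a Cohen--Macaulay domain, since $R_\m$ is one. If $R$ is Cohen--Macaulay, then dividing by a homogeneous nonzerodivisor of degree $M$ increases $a(R)$ by $M$ \cite[Section 3.6]{BH}.

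A \emph{variety} is a normal, geometrically integral, projective scheme of dimension $d\ge1$ over a perfect field of characteristic $p$. It is \emph{Fano} if $-K_X$ is $\mathbb Q$-Cartier and ample. A \emph{polarized variety} is a variety $X$ with an ample Cartier divisor $D$. A Fano variety is always taken with the Weil divisor $D=-K_X$.

\begin{definition}\cite{LeP,Pa}\label{D:section}
In both cases let $R(X,D)=\bigoplus_{j\ge0}H^0(X,\mathcal O_X(jD))$. The F-signature of $(X,D)$ is $\sig(X,D)=\sig(R(X,D))$.
\end{definition}

For a Fano variety, \cite{Pa} and \cite{LP} use the number $r\,\sig(X,-rK_X)$ with $rK_X$ Cartier. It equals $\sig(X,-K_X)$ by the transformation rule of \cite{CR}.

\begin{proposition}\label{P:section}
Let $R=R(X,D)$ be as in Definition \ref{D:section}.
\begin{enumerate}
\item[(a)] \cite{Wa} $R$ is a graded ring of dimension $d+1$ with $\Proj R=X$ and $\vol(R)=D^d$. Moreover $H^{d+1}_\m(R)_j\cong H^d(X,\mathcal O_X(jD))$ for all $j$.
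\item[(b)] \cite{Sm} If $D$ is Cartier, then $\sig(X,D)>0$ if and only if $X$ is globally F-regular. In this case $\mathcal O_X\to F_*^e\mathcal O_X$ splits for every $e$.
\end{enumerate}
\end{proposition}

\section{Technical Lemmas}\label{sec:lemmas}

\begin{lemma}\label{L:det}
Let $R$ be a domain with fraction field $L$, and let $M$ be a finitely generated torsion-free $R$-module. Let $\theta:M\to M$ be an injective $R$-linear map and let $\pi:M\to R^a$ be a surjective one. If $J$ is a nonzero ideal with $\pi\theta(M)\subseteq JR^a$, then every valuation $\nu$ of $R$ satisfies
\[
 \nu(\det\theta)\ge a\,\nu(J),
\]
where the determinant is taken on the $L$-vector space $M\otimes_RL$.
\end{lemma}

\begin{proof}
Let $V$ be the valuation ring of $\nu$, and let $M_V$ be the $V$-submodule of $M\otimes_RL$ generated by $M$. It is finitely generated and torsion-free, hence free, and $\theta(M_V)\subseteq M_V$. Therefore $M_V/\theta(M_V)$ has length $\nu(\det\theta)$ over $V$.

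The map $\pi\otimes L$ sends $M_V$ onto $V^a$ and sends $\theta(M_V)$ into $JV^a$. So $M_V/\theta(M_V)$ maps onto $(V/JV)^a$, which has length $a\,\nu(J)$.
\end{proof}

\begin{lemma}\label{L:Ie}
Keep Notation \ref{N:local}.
\begin{enumerate}
\item[(a)] If $g\in I_e(J)$, then $g^{p^{e'}}\in I_{e+e'}(J)$ for all $e'\ge1$.
\item[(b)] If $P$ is a prime ideal, then $P^{[q]}R_P\cap R\subseteq I_e(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\phi:F_*^{e+e'}(R)\to R$ be $R$-linear. The map $F_*^e(x)\mapsto\phi(F_*^{e+e'}(x^{p^{e'}}))$ is $R$-linear on $F_*^e(R)$, so its value at $F_*^e(g)$ lies in $J$.

(b) Let $wg\in P^{[q]}$ with $w\notin P$, and let $\phi:F_*^e(R)\to R$ be $R$-linear. Then $w\,\phi(F_*^e(g))=\phi(F_*^e(w^qg))$ lies in $\phi(PF_*^e(R))\subseteq P$. Hence $\phi(F_*^e(g))\in P$.
\end{proof}

\begin{lemma}\label{L:rank}
If $M'\to M\to M''\to0$ is an exact sequence of finitely generated modules over a local ring $(R,\m,K)$, then $\sharp(M,R)\le\sharp(M',R)+\mu(M'')$.
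\end{lemma}

\begin{proof}
Choose a surjection $M\to R^a$ with $a=\sharp(M,R)$. The image of $M'$ in $K^a$ has dimension $a'\ge a-\mu(M'')$. Compose with a projection $R^a\to R^{a'}$ that is bijective on this image modulo $\m$. By Nakayama's lemma, we obtain a surjection $M'\to R^{a'}$.
\end{proof}

The next two lemmas are well known (see \cite{DN} and \cite{BH}). We give the proofs for arbitrary positive gradings.

\begin{lemma}\label{L:degree}
If $R$ is a graded ring, then $R_j\subseteq I_e(\m)$ for all $j>-(q-1)a(R)$.
\end{lemma}

\begin{proof}
Suppose that $g\in R_j$ is not in $I_e(\m)$. The module $\Hom_R(F_*^e(R),R)$ is graded and its formation commutes with localization. So some homogeneous $\phi$ sends $F_*^e(g)$ outside $\m$, and therefore to a nonzero scalar. This means that the map $R\to F_*^e(R)$, $1\mapsto F_*^e(g)$, splits.

It follows that $\eta\mapsto g\,F^e(\eta)$ is injective on $H^n_\m(R)$, where $F$ is the Frobenius action. Taking $\eta\neq0$ of degree $a(R)$ gives $j+qa(R)\le a(R)$.
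\end{proof}

\begin{lemma}\label{L:relations}
Let $R=T/I$ be a Cohen--Macaulay graded ring, where $T=K[X_1,\dots,X_N]$ and $\deg X_i=w_i>0$. Then $I$ is generated by homogeneous elements of degree at most $a(R)+w_1+\dots+w_N$.
\end{lemma}

\begin{proof}
We may assume that $I\ne0$. Let $G_\bullet$ be the minimal graded free resolution of $R$ over $T$. It has length $c=N-n\ge1$. Let $t_i$ be the largest degree of a basis element of $G_i$.

The complex $\Hom_T(G_\bullet,T(-\sum w_i))$ is the minimal resolution of the canonical module of $R$, whose least degree is $-a(R)$. Hence $t_c=a(R)+\sum w_i$. The least degrees increase along a minimal resolution, which for the dual complex says that $t_1\le\dots\le t_c$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{The F-signature bounds the multiplicity}\label{ch:mult}

In this chapter we keep Notation \ref{N:local}, and we assume that $R$ is strongly F-regular.

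\section{The determinant of multiplication by $F_*^e(g)$}

\begin{discussion}\label{D:theta}
For a nonzero element $g\in R$, let $\theta_g$ be the injective $R$-linear map on $F_*^e(R)$ given by $F_*^e(x)\mapsto F_*^e(gx)$. When $R$ is a power series ring $S$, its matrix is the matrix $M_S(g,e)$ of \cite[Section 5.1]{Al}. In general $F_*^e(R)$ is not free, but $\theta_g$ still has a determinant over the fraction field. The map $\theta_g^{\,q}$ is multiplication by the scalar $g$ on a module of rank $r_e$. Hence $(\det\theta_g)^q=g^{r_e}$, and every valuation $\nu$ of $R$ satisfies
\begin{equation}\label{E:norm}
 \nu(\det\theta_g)=\frac{r_e}{q}\,\nu(g).
\end{equation}
\end{discussion}

\begin{theorem}\label{T:main}
For every nonzero ideal $J$ of $R$ and every $e\ge1$,
\[
 I_e(J)\subseteq\overline{J^{\,q\,\sig(R)}} .
\]
\end{theorem}

\begin{proof}
Let $g$ be a nonzero element of $I_e(J)$ and let $\nu$ be a valuation of $R$. Choose a surjection $\pi:F_*^e(R)\to R^{a_e(R)}$. Since $gR\subseteq I_e(J)$, every component of $\pi$ maps $\theta_g(F_*^e(R))=F_*^e(gR)$ into $J$. Lemma \ref{L:det} and equation (\ref{E:norm}) give
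\begin{equation}\label{E:level}
 \nu(g)\ge q\,\frac{a_e(R)}{r_e}\,\nu(J).
\end{equation}
By Lemma \ref{L:Ie}(a), we may apply (\ref{E:level}) to $g^{p^{e'}}$ with $e+e'$ in place of $e$. After dividing by $p^{e'}$ we get
\[
 \nu(g)\ge q\,\frac{a_{e+e'}(R)}{r_{e+e'}}\,\nu(J)\qquad\text{for all } e'\ge1 .
\]
Now let $e'$ tend to infinity.
\end{proof}

\begin{corollary}\label{C:power}
If $\lfloor q\,\sig(R)\rfloor\ge n$, then $I_e(\m)\subseteq\m^{\lfloor q\,\sig(R)\rfloor-n+1}$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{T:main} with Proposition \ref{P:BS}.
\end{proof}

\section{The multiplicity and the embedding dimension}\label{sec:mult}

\begin{theorem}\label{T:mult}
A strongly F-regular local ring $R$ of dimension $n\ge1$ satisfies
\[
 \mult(R)\le\frac{n!}{\sig(R)^{\,n-1}}\qquad\text{and}\qquad
 \edim(R)\le\frac{n!}{\sig(R)^{\,n-1}}+n-1 .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{P:sig}(a) and Corollary \ref{C:power}, for large $e$ we have
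\[
 \frac{a_e(R)}{r_e}=\frac{\ell(R/I_e(\m))}{q^n}\ge\frac{\ell\big(R/\m^{\lfloor q\,\sig(R)\rfloor-n+1}\big)}{q^n}.
\]
In the limit this becomes $\sig(R)\ge\mult(R)\,\sig(R)^n/n!$, which is the first inequality. The second follows from Proposition \ref{P:CM}(a).
\end{proof}

Proposition \ref{P:CM}(c) now gives the following result.

\begin{corollary}
Fix $n$ and $\eps$. Only finitely many Hilbert functions occur among the F-finite local rings, of all prime characteristics, with dimension $n$ and F-signature at least $\eps$.
\end{corollary}

\section{Symbolic powers}\label{sec:symbolic}

The following proof combines Theorem \ref{T:main} with the pigeonhole argument that M.~Hochster and C.~Huneke \cite{HH02} used for regular rings.

\begin{theorem}\label{T:symbolic}
If $P$ is a prime ideal of $R$ of height $h\ge1$, then
\[
 P^{(m)}\subseteq\overline{P^{\,m\,\sig(R)/h}}\qquad\text{for all } m\ge1 .
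\]
In particular, $P^{(m)}\subseteq P^j$ whenever $m\ge h(j+n-1)/\sig(R)$.
\end{theorem}

\begin{proof}
The first assertion is clear for $P=\m$, because $\sig(R)\le1$. Otherwise $R_P$ has an infinite residue field, so $PR_P$ has a reduction $Q$ generated by $h$ elements. Thus there is an integer $c$ such that
\[
 P^{hq+c}R_P\subseteq Q^{hq}\subseteq Q^{[q]}\subseteq P^{[q]}R_P\qquad\text{for all } q .
\]
Let $g\in P^{(m)}$ and put $k=\lceil(hq+c)/m\rceil$. Then $g^k\in I_e(P)$ by Lemma \ref{L:Ie}(b). Theorem \ref{T:main} gives $k\,\nu(g)\ge q\,\sig(R)\,\nu(P)$ for every valuation $\nu$ of $R$. Since $k/q$ tends to $h/m$, the first assertion follows. The second follows from Proposition \ref{P:BS}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Boundedness of graded rings and of Fano varieties}\label{ch:bounded}

In this chapter we keep Notation \ref{N:graded}. Neither the field nor its characteristic is fixed.

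\section{The degrees of the generators}\label{sec:generators}

\begin{theorem}\label{T:gens}
Let $R$ be a graded ring of dimension $n$ with $\sig(R)>0$. Then $a(R)<0$, and $R$ is generated as a $K$-algebra by homogeneous elements of degree less than
\[
 \frac{(n+1)\,|a(R)|}{\sig(R)} .
\]
\end{theorem}

\begin{proof}
If $a(R)\ge0$, then Lemma \ref{L:degree} gives $\m\subseteq I_e(\m)$ for all $e$, and so $\sig(R)=0$. Hence $a(R)<0$.

Let $g\in R_j$ with $j>0$, and put $k=\lceil q|a(R)|/j\rceil$. By Lemma \ref{L:degree} we have $g^k\in I_e(\m)$. Theorem \ref{T:main} gives $k\,\nu(g)\ge q\,\sig(R)\,\nu(\m)$ for every valuation $\nu$ of $R_\m$. Letting $q$ tend to infinity, we get
\[
 \nu(g)\ge\frac{j\,\sig(R)}{|a(R)|}\,\nu(\m).
\]
If $j\ge(n+1)|a(R)|/\sig(R)$, then $g\in\overline{\m^{n+1}R_\m}$. By Proposition \ref{P:BS} it follows that $g\in\m^2R_\m\cap R=\m^2$. So $\m/\m^2$ vanishes in all such degrees $j$.
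\end{proof}

\section{When do graded rings form a bounded family?}\label{sec:graded}

\begin{definition}
A class of algebras over fields is \emph{bounded} if there are a finitely generated $\mathbb Z$-algebra $A$ and a finitely generated $A$-algebra $\mathcal R$ with the following property: each member, defined over a field $K$, is isomorphic to $\mathcal R\otimes_AK$ for some homomorphism $A\to K$.

A class of varieties is \emph{bounded} if, in the same sense, its members are fibres of one projective morphism between schemes of finite type over $\mathbb Z$.
\end{definition}

The number $|a(R)|^n\vol(R)$ does not change when the grading is rescaled. It plays the role of the normalized volume of the grading. Example \ref{X:unbounded} shows that it has to be controlled.

\begin{theorem}\label{T:graded}
Fix $n$, $\eps$ and $C>0$. The graded rings $R$ of dimension $n$ with
\[
 \sig(R)\ge\eps\qquad\text{and}\qquad|a(R)|^n\vol(R)\le C
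\]
form a bounded class.
\end{theorem}

\begin{proof}
Let $g_1,\dots,g_N$ be minimal homogeneous generators of $R$, and let $w=\deg g_1$ be the least of their degrees. Put $\beta=(n+1)|a(R)|/\eps$. By Theorems \ref{T:mult} and \ref{T:gens},
\begin{equation}\label{E:bounds}
 N\le n!\,\eps^{1-n}+n-1\qquad\text{and}\qquad w\le\deg g_i<\beta\quad\text{for all } i .
\end{equation}

Since $R$ is a domain, $g_1$ is transcendental over $K$. Extend it to a set of $n$ algebraically independent generators. The subring they generate has volume at least $1/(w\beta^{n-1})$, and hence so does $R$. Therefore
\[
 \frac{\beta}{w}\le\beta^n\vol(R)\le C\Big(\frac{n+1}{\eps}\Big)^n .
\]

Write $R=K[X_1,\dots,X_N]/I$ with $X_i\mapsto g_i$. By Lemma \ref{L:relations}, the ideal $I$ is generated in weighted degrees less than $N\beta$. These generators have ordinary degree less than $N\beta/w$.

We have found integers $N_0$ and $D_0$, depending only on $n$, $\eps$ and $C$, such that $R$ is defined by polynomials of degree at most $D_0$ in $N_0$ variables. (If $N<N_0$, add variables and set them equal to zero.) At most $\binom{N_0+D_0}{N_0}$ polynomials are needed. Take this many generic polynomials of degree $D_0$. Let $A$ be the polynomial ring over $\mathbb Z$ in their coefficients, and let $\mathcal R$ be the $A$-algebra that they define.
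\end{proof}

\section{Polarized varieties and Fano varieties are bounded}\label{sec:varieties}

\begin{lemma}\label{L:ainv}
Let $(X,D)$ be a polarized variety or a Fano variety of dimension $d$, and let $R=R(X,D)$. If $\sig(R)>0$, then $|a(R)|\le d+1$. In the Fano case $a(R)=-1$.
\end{lemma}

\begin{proof}
Let $D$ be Cartier. Since $R$ is Cohen--Macaulay, the Grothendieck--Serre formula reads
\[
 \dim_KR_j-\chi(X,\mathcal O_X(jD))=(-1)^{d+1}\dim_KH^{d+1}_\m(R)_j .
\]
So the polynomial $\chi(X,\mathcal O_X(jD))$, which has degree $d$, vanishes at all integers $j$ with $a(R)<j<0$. This gives $|a(R)|-1\le d$.

If $D=-K_X$, then Proposition \ref{P:section}(a) and duality show that $H^{d+1}_\m(R)_j$ is dual to $H^0(X,\mathcal O_X((j+1)K_X))$. This space is nonzero for $j=-1$ and zero for $j\ge0$.
\end{proof}

\begin{theorem}\label{T:varieties}
Fix $d$ and $\eps$. Let $(X,D)$ be a polarized variety or a Fano variety of dimension $d$ with $\sig(X,D)\ge\eps$.
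\begin{enumerate}
\item[(a)] $D^d\le(d+1)!/\eps^{d}$.
\item[(b)] The ring $R(X,D)$ is generated in degrees less than $(d+1)(d+2)/\eps$. In the Fano case it is generated in degrees less than $(d+2)/\eps$.
\item[(c)] The varieties $X$ and the rings $R(X,D)$ that occur, over all perfect fields of all positive characteristics, form bounded classes.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $R=R(X,D)$, which has dimension $d+1$.

(a) The inclusions $\m^m\subseteq\bigoplus_{j\ge m}R_j$ give $D^d=\vol(R)\le\mult(R)$. Now apply Theorem \ref{T:mult}.

(b) This follows from Theorem \ref{T:gens} and Lemma \ref{L:ainv}.

(c) The number of minimal generators of $R$ is bounded by Theorem \ref{T:mult}, and their degrees are positive integers bounded by (b). Hence only finitely many degree vectors $\mathbf w=(w_1,\dots,w_N)$ occur. By Lemma \ref{L:relations}, the relations are generated in degrees less than $\sum w_i$.

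Fix $\mathbf w$. For each $j$ with $0<j<\sum w_i$, take as many generic forms of weighted degree $j$ as there are monomials of that degree. They define a graded algebra $\mathcal R_{\mathbf w}$ over the polynomial ring $A_{\mathbf w}$ generated over $\mathbb Z$ by their coefficients. Each ring $R$ is isomorphic, as a graded ring, to some $\mathcal R_{\mathbf w}\otimes_{A_{\mathbf w}}K$. Consequently $X=\Proj R$ is a fibre of the projective morphism
\[
 \coprod_{\mathbf w}\Proj\mathcal R_{\mathbf w}\longrightarrow H=\coprod_{\mathbf w}\Spec A_{\mathbf w}. \qedhere
\]
\end{proof}

\begin{corollary}\label{C:lift}
Fix $d$ and $\eps$.
\begin{enumerate}
\item[(a)] There is an integer $p_0$ such that every $X$ as in Theorem \ref{T:varieties}, over a perfect field $K$ of characteristic $p>p_0$, lifts to a flat projective scheme over the ring of Witt vectors $W(K)$.
\item[(b)] Over a given finite field, there are only finitely many such pairs $(X,\mathcal O_X(D))$ up to isomorphism.
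\end{enumerate}
\end{corollary}

\begin{proof}
We use the family over $H$ constructed above.

(a) By generic flatness, generic smoothness over $\mathbb Q$ and Noetherian induction, $H$ is a finite disjoint union of integral affine locally closed subschemes $H_i$ with two properties. First, the family is flat over $H_i$. Second, $H_i$ either is smooth over $\mathbb Z$ or lies over a single prime. Let $p_0$ exceed the primes that arise in the second way.

If $p>p_0$, the $K$-point of $H$ that defines $X$ lies in some $H_i$ that is smooth over $\mathbb Z$. It therefore lifts to a $W(K)$-point of $H_i$, and we pull the family back along this point.

(b) The scheme $H$ has finitely many points with values in a finite field, and the graded ring $R(X,D)$ determines $X$ and $\mathcal O_X(D)$.
\end{proof}

\begin{remark}
S.~Pande \cite{Pa} introduced a Frobenius version $\alpha_F(X)$ of the alpha invariant of a globally F-regular Fano variety. It is shown there that
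\[
 \sig(X,-K_X)\ge\frac{\alpha_F(X)^{d+1}(-K_X)^d}{(d+1)!} .
\]
So Theorem \ref{T:varieties} bounds the Fano varieties with $\alpha_F(X)\ge\eps$ and $(-K_X)^d\ge\eps$. This is an analogue of Jiang's theorem \cite{Ji} in characteristic $p$. Global F-regularity and a lower bound for the degree do not suffice, as the toric surfaces $\mathbb P(1,1,r)$ show.
\end{remark}

\section{Effective very ampleness}\label{sec:ample}

We now make the embedding of a polarized variety explicit. The passage from a subscheme to its Frobenius thickening is a familiar device, used for instance in \cite{MS}.

\begin{theorem}\label{T:ample}
Let $(X,D)$ be a polarized variety of dimension $d$ over an algebraically closed field, with $\sig(X,D)>0$. Then $mD$ is very ample for every integer
\[
 m>\frac{2d\,(d+1)^2(d+2)^2}{\sig(X,D)^2} .
\]
\end{theorem}

\begin{proof}
Let $R=R(X,D)$, $\mathcal L=\mathcal O_X(D)$ and $\beta=(d+1)(d+2)/\sig(X,D)$. By Theorem \ref{T:varieties}(b), $R$ has generators $g_i$ of degrees $w_i<\beta$. Put $B=\lfloor2\beta^2\rfloor$, so that $m>dB$. Let $Z\subset X$ be a subscheme of length two, with ideal sheaf $\mathcal I$. We must show that $R_m\to H^0(Z,\mathcal L^m)$ is onto.

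Let $x$ be a closed point of $X$, and choose a generator $g_k$ that does not vanish at $x$. For each $i$ there is a scalar $c_i$ such that $g_i^{w_k}-c_ig_k^{w_i}$ vanishes at $x$. These forms have degree less than $\beta^2$. They have finitely many common zeros, because the quotient of $R$ by them is finite over $K[g_k]$. The sheaf $\mathcal I$ contains the product of the ideal sheaves of two points, which may coincide. Taking products, we obtain forms of degree at most $B$ that vanish on $Z$ and have finitely many common zeros.

Choose $c$ such that $\mathcal L^j$ is globally generated for all $j\ge c$, and put $M=Bq+c$. Then the sections of $\mathcal I^{[q]}\otimes\mathcal L^M$ have finitely many common zeros. So $d$ general ones, $h_1,\dots,h_d$, cut out a finite scheme $Z'$. It contains the scheme $Z_q$ defined by $\mathcal I^{[q]}$.

As $R$ is Cohen--Macaulay, the $h_i$ form a regular sequence. The one-dimensional ring $R'=R/(h_1,\dots,h_d)$ thus has $a(R')=a(R)+dM<dM$. Hence $R_j\to H^0(Z',\mathcal L^j)$ is onto for all $j\ge dM$, and so is $R_j\to H^0(Z_q,\mathcal L^j)$. For large $q$ we have $mq\ge dM$.

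Let $\sigma\in H^0(Z,\mathcal L^m)$. Its $q$-th power is a well-defined section of $\mathcal L^{mq}$ on $Z_q$, and we lift it to $\tau\in R_{mq}$. By Proposition \ref{P:section}(b), the map $\mathcal L^m\to F_*^e(\mathcal L^{mq})$ has a splitting $\phi$. Being $\mathcal O_X$-linear, $\phi$ sends $F_*^e(\mathcal I^{[q]}\mathcal L^{mq})$ into $\mathcal I\mathcal L^m$. Therefore $\phi(F_*^e(\tau))\in R_m$ restricts to $\sigma$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Compactness for complete local rings}\label{ch:compact}

In this chapter $K$ is a finite field, and we fix $n\ge1$ and $\eps$.

\begin{definition}
Let $\mathcal S_n(\eps)$ be the class of complete local $K$-algebras with residue field $K$, dimension $n$ and F-signature at least $\eps$. A sequence of complete local $K$-algebras $(R_i,\m_i)$ \emph{converges} to $(R,\m)$ if, for each $j$, we have $R_i/\m_i^j\cong R/\m^j$ for all large $i$.
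\end{definition}

T.~Polstra and I.~Smirnov \cite{PS} studied the continuity of the F-signature under perturbations of this kind. The last step of the next proof is the uniform convergence argument of \cite{Tu,PT,PS}. The existence of a limit, and its strong F-regularity, come from Chapter \ref{ch:mult}.

\begin{theorem}\label{T:compact}
Every sequence in $\mathcal S_n(\eps)$ has a subsequence that converges to a member of $\mathcal S_n(\eps)$.
\end{theorem}

\begin{proof}
Let $(R_i)$ be a sequence in $\mathcal S_n(\eps)$.

\medskip\noindent\emph{Step 1: construction of the limit.}
By Theorem \ref{T:mult}, the multiplicities and the embedding dimensions of the $R_i$ are bounded. So we can write $R_i=T/J_i$ for one power series ring $(T,\n)$ over $K$. Each ring $T/\n^j$ is finite. After passing to a subsequence, we may therefore assume that $J_i+\n^j$ is independent of $i$ for $i\ge j$. Since $T$ is complete, there is an ideal $J$ with $J+\n^j=J_i+\n^j$ for $i\ge j$. The sequence converges to $R=T/J$.

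The two bounds of Proposition \ref{P:CM}(b) pass to the limit and show that $\dim R=n$. Choose $x_1,\dots,x_n\in\n$ that form a system of parameters of $R$, say $\n^c\subseteq J+(x)$. Nakayama's lemma gives $\n^c\subseteq J_i+(x)$ for $i>c$. Consequently
\begin{equation}\label{E:trunc}
 J_i+(x)^j=J+(x)^j\qquad\text{for } i>cj .
\end{equation}
Discard the terms with $i\le c$. Put $A=K[\![x_1,\dots,x_n]\!]$, and choose $y_1,\dots,y_\lambda\in T$ that give a basis of $R/(x)$. Each $R_i$ is Cohen--Macaulay, so it is a free $A$-module with basis $y_1,\dots,y_\lambda$. By (\ref{E:trunc}), the same is true of $R$.

We identify all these rings with $A^\lambda$. For fixed $e$, we identify $F_*^e(R)$ and all the $F_*^e(R_i)$ with the free $A$-module $F_*^e(A)^\lambda$, of rank $\lambda q^n$. By (\ref{E:trunc}), the matrices over $A$ by which $y_k$ acts on $R_i$ and on $F_*^e(R_i)$ converge to the corresponding matrices for $R$.

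\medskip\noindent\emph{Step 2: free summands survive in the limit.} We claim that
\begin{equation}\label{E:usc}
 a_e(R)\ge\limsup_{i\to\infty}a_e(R_i)\qquad\text{for every } e .
\end{equation}
Suppose that $a_e(R_i)\ge a$ for infinitely many $i$. For these $i$, choose $R_i$-linear maps
\[
 \alpha_i:R_i^a\to F_*^e(R_i)\qquad\text{and}\qquad\pi_i:F_*^e(R_i)\to R_i^a
\]
with $\pi_i\alpha_i=1$. They are matrices of fixed size over the compact ring $A$, so along a subsequence they converge to matrices $\alpha$ and $\pi$. The limits commute with the action of each $y_k$, hence they are $R$-linear, and $\pi\alpha=1$. This proves (\ref{E:usc}).

\medskip\noindent\emph{Step 3: the limit is strongly F-regular.}
Let $e$ be so large that $j=\lfloor q\eps\rfloor-n+1$ is positive. Corollary \ref{C:power} and Proposition \ref{P:CM}(b) give
\[
 a_e(R_i)=\ell(R_i/I_e(\m_i))\ge\ell(R_i/\m_i^{\,j})\ge\frac{j^n}{n!}\qquad\text{for all } i .
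\]
By (\ref{E:usc}) we get $\sig(R)\ge\eps^n/n!>0$. In particular $R$ is a domain.

\medskip\noindent\emph{Step 4: the limit has F-signature at least $\eps$.}
The module $F_*^1(R)$ has rank $p^n$ over $R$, so we can choose $p^n$ linearly independent elements in it. They define an injective map $R^{p^n}\to F_*^1(R)$ between free $A$-modules of rank $\lambda p^n$. Let $\delta\in A$ be its determinant, which is nonzero, and let $o$ be the order of $\delta$.

Under our identifications, the same elements define $R_i$-linear maps $R_i^{p^n}\to F_*^1(R_i)$, whose determinants $\delta_i$ converge to $\delta$. So for all large $i$ the element $\delta_i$ has order $o$, and we consider only these $i$. The cokernel $C_i$ is a quotient of $(A/\delta_iA)^{\lambda p^n}$. Since $(x)^{nq}\subseteq(x)^{[q]}$, we obtain
\[
 \mu(F_*^e(C_i))=\ell(C_i/\m_i^{[q]}C_i)\le\lambda p^n\,\ell\big(A/(\delta_iA+(x)^{nq})\big)\le\lambda p^no\,(nq)^{n-1}.
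\]
Write the right side as $Cq^{n-1}$, where $C$ is independent of $i$ and $e$. Lemma \ref{L:rank}, applied to the exact sequence
\[
 F_*^e(R_i)^{p^n}\to F_*^{e+1}(R_i)\to F_*^e(C_i)\to0,
\]
gives $a_{e+1}(R_i)\le p^na_e(R_i)+Cq^{n-1}$. Dividing by $(pq)^n$ and summing over the exponents from $e$ onwards, we find
\[
 \eps\le\sig(R_i)\le\frac{a_e(R_i)}{q^n}+\frac{2C}{q}.
\]
By (\ref{E:usc}), it follows that $\eps\le a_e(R)/q^n+2C/q$ for every $e$. Hence $\sig(R)\ge\eps$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Specific hypersurfaces and Veronese rings}\label{ch:examples}

In this chapter $K$ is a perfect field of characteristic $p$.

\section{The ring $K[\![x,u,v]\!]/(x^d+uv)$ attains the bound}

\begin{proposition}
The number $\sig(R)$ cannot in general be replaced by a larger one in Theorem \ref{T:main} or in the first assertion of Theorem \ref{T:symbolic}.
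\end{proposition}

\begin{proof}
Let $R=K[\![x,u,v]\!]/(x^d+uv)$ with $d\ge2$. Then $\sig(R)=1/d$ by \cite{HL} or \cite[Section 6.1]{Al}. The ideal $P=(x,u)$ is a prime of height one. Since $uv\in P^d$ and $v\notin P$, we have $u\in P^{(d)}$. Theorem \ref{T:symbolic} asserts that $P^{(d)}\subseteq\overline{P^t}$ with $t=1$.

Embed $R$ in $K[\![y,z]\!]$ by $x=yz$, $u=y^d$ and $v=-z^d$. The monomial valuation with $\nu(y)=1$ and $\nu(z)=d-1$ satisfies $\nu(u)=\nu(x)=\nu(P)>0$. Hence $u\notin\overline{P^t}$ for any $t>1$. This settles the claim for Theorem \ref{T:symbolic}. A larger constant in Theorem \ref{T:main} would give a larger one in Theorem \ref{T:symbolic}, by the same proof.
\end{proof}

\section{The exponent in the multiplicity bound}

\begin{example}
Let $n\ge2$, and let $R$ be the $r$-th Veronese subring of $K[\![x_1,\dots,x_n]\!]$, where $p\nmid r$. Then $\mult(R)=r^{n-1}$, and $\sig(R)=1/r$ by \cite{WY}. So $\mult(R)\,\sig(R)^{n-1}=1$ for every such $r$. The exponent $n-1$ in Theorem \ref{T:mult} is therefore optimal. We do not claim that the constant $n!$ is optimal.
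\end{example}

\section{A convergent sequence that is not bounded}

\begin{example}\label{X:unbounded}
Let $K$ be finite of odd characteristic. For $k\ge3$ prime to $p$, let
\[
 R_k=K[x,y,u,v]/(x^2+y^k+uv),
\]
graded by $\deg x=\deg u=\deg v=k$ and $\deg y=2$.

For the hypersurface defined by a polynomial $G$ in a polynomial ring $T$ with homogeneous maximal ideal $\n$, the number $a_e$ at the origin is the rank of multiplication by $G^{q-1}$ on $T/\n^{[q]}$. This follows from Fedder's description \cite{Fe} of the maps $F_*^e(T/G)\to T/G$. The rank cannot increase when $G$ is replaced by its form of least ordinary degree, which here is $x^2+uv$. By \cite[Sections 6.1 and 6.2]{Al}, the hypersurface $x^2+uv$ in four variables has F-signature $1/2$. Hence $\sig(R_k)\ge1/2$ for all $k$.

The rings $R_k$ have Tjurina numbers $k-1$, so they are pairwise non-isomorphic. As $K$ is finite, they do not form a bounded class. This agrees with Theorem \ref{T:graded}, because $|a(R_k)|^3\vol(R_k)=(k+2)^3/k^2$ is unbounded. On the other hand, their completions converge to $K[\![x,y,u,v]\!]/(x^2+uv)$, which lies in $\mathcal S_3(1/2)$, as Theorem \ref{T:compact} requires.
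\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
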